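\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,times}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\KK}{\operatorname{K}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cplx}{{\mathbb C}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\F}{{\mathscr F}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\iso}{\mathrm{iso}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
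\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Finite \'etale quasi-sections \\ and the $K(\pi,1)$ property of local rings}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spectrum of every local ring, with arbitrary singularities and in any characteristic, is a $K(\pi,1)$ for the \'etale topology. The same holds for $R$ and for $R[1/p]$, when connected, whenever the prime $p$ lies in the Jacobson radical of $R$. It follows that on any scheme, Zariski covers and finite \'etale covers suffice to compute \'etale cohomology with finite locally constant coefficients. These results come from an existence theorem: over the same rings, a smooth quasi-projective morphism with a finite syntomic quasi-section has a finite \'etale one. In particular, we answer a question of Gabber, Liu and Lorenzini over $p$-adic affinoid algebras.
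\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
This paper gives a method for replacing ramified finite covers of an affine scheme by unramified ones. We use it to: (i) show that local rings, and Zariski neighborhoods of the special fiber in mixed characteristic, are \'etale $K(\pi,1)$ spaces, (ii) compute the \'etale cohomology of an arbitrary scheme from open covers and finite \'etale covers, and (iii) construct finite \'etale quasi-sections of smooth morphisms over $p$-adic bases.

By a \emph{local system} we mean a locally constant \'etale sheaf of finite abelian groups. A connected scheme $X$ with geometric point $\bar x$ is a $K(\pi,1)$ if the natural map
\[
\HH^*(\pi_1(X,\bar x),\F_{\bar x}) \longrightarrow \HH^*(X,\F)
\]
is an isomorphism for every local system $\F$. For affine $X$, this amounts to asking that each class of positive degree vanish on some finite \'etale cover. Every such class vanishes on some \'etale cover, and also on some finite cover. The problem is to achieve both at once.

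\subsubsection*{Local rings and the $K(\pi,1)$ property}
M.~Artin showed that a smooth variety in characteristic $0$ has a basis of open sets that are $K(\pi,1)$ spaces \cite[Exp.~XI]{SGA4}. Its local rings are therefore $K(\pi,1)$ spaces as well. For use in $p$-adic Hodge theory, G.~Faltings proved that a smooth scheme over a discrete valuation ring of mixed characteristic is covered by open sets with $K(\pi,1)$ generic fibers \cite{Faltings}. P.~Achinger extended this to log smooth schemes, working \'etale locally \cite{AchingerLog}. All three proofs rest on fibrations in curves and need a smoothness hypothesis.

Achinger later proved that every connected affine scheme of characteristic $p$ is a $K(\pi,1)$ \cite{Achinger}. He deduced the same for $R$ and $R[1/p]$ when $R$ is noetherian and \emph{henselian} along $p$, and for noetherian affinoids over $\Q_p$; for affinoids and $p$-torsion coefficients the result is due to P.~Scholze \cite[Theorem 4.9]{Scholze}. These theorems leave open whether an arbitrary scheme is a $K(\pi,1)$ at each point for the \emph{Zariski} topology. For instance, they do not treat the local ring of a complex variety at a singular point, or the local ring of an arithmetic scheme at a closed point. Our first result settles this question.

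\begin{thmintro}[See Theorem~\ref{thm:kpi1} and Lemma~\ref{lem:examplesZ}]
\label{thm:main1}
Assume $A$ is one of the following:
\begin{enumerate}[noitemsep,topsep=1pt]
\item a semi-local ring;
\item a ring whose Jacobson radical contains a prime number $p$;
\item a ring $R[1/p]$, where $p$ lies in the Jacobson radical of $R$;
\item a complete Huber ring in which $p$ is topologically nilpotent.
\end{enumerate}
If $\F$ is a local system on $\Spec A$ and $i>0$, then every class in $\HH^i(\Spec A,\F)$ vanishes on a finite \'etale cover. In particular, if $\Spec A$ is connected, then it is a $K(\pi,1)$.
\end{thmintro}

\begin{remintro}
No noetherian or henselian hypothesis is imposed. Case (2) contains all ${\mathbb F}_p$-algebras, so we also recover the main theorem of \cite{Achinger}. The proofs given there use T.~Saito's work on characteristic cycles and, in mixed characteristic, perfectoid spaces. Ours uses neither. Its one deep cohomological input, which is also used in \cite{Achinger}, is Gabber's affine analog of proper base change \cite{Gabber}.
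\end{remintro}

\subsubsection*{\'Etale cohomology and the isotrivial topology}
Before the \'etale topology was defined, J.-P.~Serre studied bundles that become trivial on finite \'etale covers of Zariski open sets, and called them locally isotrivial \cite{Serre}. Accordingly, write $X_{\iso}$ for the category of \'etale $X$-schemes with the topology generated by Zariski covers and finite \'etale surjections, and $\varepsilon: X_{\et}\to X_{\iso}$ for the change of topology. Achinger calls this the naive \'etale topology, and proves the following statement for schemes of characteristic $p$ \cite[\S 1]{Achinger}.

\begin{thmintro}[See Theorem~\ref{thm:isotrivial}]
\label{thm:main2}
For every scheme $X$ and every local system $\F$ on $X$, the map
\[
\HH^*(X_{\iso},\varepsilon_*\F)\longrightarrow \HH^*(X_{\et},\F)
\]
is an isomorphism.
\end{thmintro}

\begin{remintro}
It is suggested in \cite[\S 1]{Achinger} that the comparison should extend to constructible sheaves. Example~\ref{ex:constructible} shows that it does not, even on the affine line.
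\end{remintro}

\subsubsection*{Finite \'etale quasi-sections}
Following A.~Tamagawa, a \emph{quasi-section} of $Y\to S$ is an $S$-morphism $T\to Y$ with $T\to S$ surjective. It need not be an immersion. It is called finite \'etale, or finite syntomic, if $T\to S$ is so. O.~Gabber, Q.~Liu and D.~Lorenzini proved that a smooth projective surjection onto an affine scheme has a finite syntomic quasi-section, and asked whether it has a finite \'etale one \cite[Theorem 6.3 and Remark 6.7]{GLL}. The positive result they record is Tamagawa's unramified form of the theorem of Rumely and Moret-Bailly, in which $S$ is a smooth affine curve over a finite field \cite{Tamagawa}. The next theorem, from which the previous two are deduced, allows bases of any dimension, including many of characteristic $0$.

\begin{thmintro}[See Theorem~\ref{thm:quasisection}]
\label{thm:main3}
Assume $A$ is as in Theorem~\ref{thm:main1}. A smooth quasi-projective $A$-scheme has a finite \'etale quasi-section if and only if it has a finite syntomic quasi-section. In particular, every smooth projective surjection onto $\Spec A$ has a finite \'etale quasi-section.
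\end{thmintro}

For example, every vector bundle on an affinoid space over $\Q_p$ becomes a sum of line bundles on a finite \'etale cover (Corollary~\ref{cor:splitting}). This is false for affinoid spaces over $\cplx(\!(t))$ and for complex affine varieties (Example~\ref{ex:charzero}). Over a semi-local ring the projective case follows from Bertini's theorem; it is the case of affine $A$-schemes that is needed for Theorem~\ref{thm:main1}.

\subsubsection*{Overview of sections}
Section~\ref{sec:framed} works over an arbitrary affine base $S$. We attach an obstruction in $\KK_0$ to a finite syntomic quasi-section of $Y$, and show that it can be removed by passing to a further cover. We then produce a scheme over $Y$ that carries both an \'etale map $g$ and a finite map $h$ to $\A^n_S$. In Section~\ref{sec:etale} we show that, over our rings and for a sufficiently divisible integer $q$, the equations $h_i^q+g_i=0$ define a finite \'etale quasi-section. Section~\ref{sec:kpi1} contains the applications to cohomology.

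\subsubsection*{Preliminaries/Notation}
Rings are commutative and unital, and $\Jac(R)$ is the Jacobson radical of $R$. Throughout, $S=\Spec A$ is an affine scheme. A \emph{cover} is a surjective morphism. A morphism is \emph{syntomic} if it is flat and locally of finite presentation, with local complete intersection fibers. Cohomology is \'etale cohomology, except for coherent sheaves. We freely use the limit arguments of \cite[\S 8]{EGAIV}, and the fact that \'etale cohomology commutes with filtered colimits of rings.

A \emph{valuation} on a ring $C$ is a Krull valuation, written multiplicatively, on the residue field of a prime of $C$. An element $x\in C$ is integral over a subring $C'$ if and only if $|x|\le 1$ for every valuation on $C$ that is bounded by $1$ on $C'$; see \cite[Lemma 3.3]{Huber}, applied with the discrete topology.

\section{Framed covers and Noether normalization}
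\label{sec:framed}
In this section the ring $A$ is arbitrary. Noether normalization usually fails over a base that is not a field. We show that it holds on a suitable open subset once there is a finite quasi-section cut out by the expected number of equations (Proposition~\ref{prop:noether}). Such quasi-sections are supplied by Proposition~\ref{prop:framing} and Lemma~\ref{lem:neighborhood}.

\subsection{Framing finite syntomic covers}

\subsubsection*{The virtual conormal class}
If $T\to S$ is finite syntomic, its cotangent complex is perfect, and we write $\nu(T/S)\in \KK_0(T)$ for the negative of its class. If $T$ is closed in a smooth $S$-scheme $P$, with ideal $I$, then $I/I^2$ is locally free and
\[
\nu(T/S)=[I/I^2]-[\Omega_{P/S}|_T].
\]
For a further finite syntomic morphism $\rho:T'\to T$, the transitivity triangle gives
\begin{equation}
\label{eq:additive}
\nu(T'/S)=\nu(T'/T)+\rho^*\nu(T/S).
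\end{equation}

\begin{defn}
A finite syntomic morphism $T\to S$ is \emph{framed} if $\nu(T/S)=0$.
\end{defn}

The word is borrowed from the theory of framed correspondences \cite{EHKSY}, though we do not keep track of a trivialization.

\begin{ex}
\label{ex:thickening}
Let $M$ be a line bundle on $T$ and let $a\ge 1$. Let $T'\subset \Spec\Sym M$ be defined by the ideal generated by $M^{\otimes a}$. Then $T'\to T$ is a finite syntomic cover of degree $a$, and $\nu(T'/T)$ is the pullback of $[M^{\otimes a}]-[M]$.
\end{ex}

\subsubsection*{Removing the obstruction}
Changing a conormal bundle by a nilpotent thickening is a familiar device in the study of set-theoretic complete intersections \cite{Ferrand,Lyubeznik}. After a splitting construction, the thickenings of Example~\ref{ex:thickening} are all that we need.

\begin{lem}
\label{lem:monoid}
Let $L_1,\dots,L_r$ be line bundles on an affine scheme $T$ with $\bigoplus L_i\cong\O_T^r$. For $\lambda\in\Z^r$, write $x^\lambda\in \KK_0(T)$ for the class of $\bigotimes L_i^{\otimes\lambda_i}$. Then every element $\sum n_\lambda x^\lambda$ with $\sum n_\lambda=0$ is a finite sum of elements $x^{a\lambda}-x^\lambda$, where $\lambda\in\Z^r$ and $a\ge1$.
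\end{lem}

\begin{proof}
Let $\Gamma$ be the additive monoid generated by the elements $x^{a\lambda}-x^\lambda$. The $j$-th elementary symmetric function of the classes $[L_i]$ is $[\Lambda^j\O_T^r]=\binom rj$. Hence any symmetric Laurent polynomial takes the same value at $([L_1],\dots,[L_r])$ as at $(1,\dots,1)$. In particular,
\[
\sum_{w\in {\mathfrak S}_r}\bigl(x^{a\,w\lambda}-x^{w\lambda}\bigr)=0,
\]
so $\Gamma$ is a group.

Elements of rank $0$ in $\KK_0(T)$ are nilpotent \cite[Chapter IX, \S 4]{Bass}. Thus $(1-x^\lambda)^m=0$ for some $m\geq 1$, and expanding gives
\[
1-x^\lambda=\sum_{a=1}^m(-1)^{a+1}\binom ma\bigl(x^{a\lambda}-x^\lambda\bigr)\in\Gamma .
\]
The elements in the statement are integer combinations of the $1-x^\lambda$.
\end{proof}

We use the following case of \cite[Theorem 5.1]{GLL}. If $Z\to T$ is projective and finitely presented, $T$ is affine, and $\O(1)$ is relatively very ample, then some positive power of $\O(1)$ has a section whose zero locus contains no positive-dimensional irreducible component of any fiber.

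\begin{prop}
\label{prop:framing}
If $T\to S$ is a finite syntomic cover, then there is a finite syntomic cover $T'\to T$ such that $T'\to S$ is framed.
\end{prop}

\begin{proof}
Embed $T$ in $\A^n_S$, with conormal bundle $E$, so that $\nu(T/S)=[E]-n$. Choose $E'$ with $E\oplus E'\cong\O_T^r$, and let $\Phi\to T$ be the product of the full flag bundles of $E$ and $E'$. Write $e$ for its relative dimension and $L_1,\dots,L_r$ for the graded pieces of the two universal flags. Then $\Omega_{\Phi/T}$ is filtered with $e$ graded pieces of the form $L_i\otimes L_j^{-1}$, and some monomial $\O(1)$ in the $L_i$ is relatively very ample.

Suppose $Z\subset\Phi$ is closed and syntomic over $T$, with non-empty fibers of pure dimension $d\geq 1$. A section provided by the result just quoted is a non-zero-divisor on each fiber, because the fibers are Cohen--Macaulay. Its zero scheme is therefore an effective Cartier divisor on $Z$, and is syntomic over $T$ \cite[11.3.8]{EGAIV}, with non-empty fibers of pure dimension $d-1$. Starting from $\Phi$ and repeating this $e$ times, we obtain a finite syntomic cover $T_1\to T$ with $T_1\subset\Phi$ and
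\[
\nu(T_1/S)=\sum_{j=1}^e[\O(-m_j)]-[\Omega_{\Phi/T}]+[E]-n
\]
for some integers $m_j$, all bundles being restricted to $T_1$.

The flags split on the affine scheme $T_1$, so $\bigoplus L_i$ is trivial there. The right-hand side above is an integer combination of monomials in the $[L_i]$ whose coefficients sum to $0$. By Lemma~\ref{lem:monoid}, we may write $-\nu(T_1/S)=\sum_k([M_k^{\otimes a_k}]-[M_k])$ for line bundles $M_k$ on $T_1$. Apply Example~\ref{ex:thickening} successively to the pullbacks of the $M_k$, with exponents $a_k$. By \eqref{eq:additive}, the resulting scheme $T'$ is framed over $S$.
\end{proof}

\begin{lem}
\label{lem:neighborhood}
Let $Y\to S$ be smooth and quasi-projective, and suppose it has a finite syntomic quasi-section. Then there exist $n\ge1$, an affine scheme $V$ \'etale over $\A^n_S$, an $S$-morphism $V\to Y$, and functions $f_1,\dots,f_n$ on $V$ whose zero scheme is finite and surjective over $S$.
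\end{lem}

\begin{proof}
By Proposition~\ref{prop:framing} there is a framed quasi-section $\sigma:T\to Y$. Jouanolou's device \cite[Proposition 4.4]{Weibel} gives a vector bundle torsor over $Y$ with affine total space. Since $T$ is affine, $\sigma$ lifts to this torsor, so we may assume $Y$ is affine.

Embed $T$ in $\A^n_S$. The conormal bundle is stably free, and after adding coordinates that vanish on $T$ we may assume that it is free and that $n\geq 1$. Now, if $B$ is a smooth $R$-algebra, any $R$-algebra map $B\to R/I$ lifts to a map $B\to R'$, where $R'$ is an \'etale $R$-algebra with $R'/IR'=R/I$ \cite[Tag 07M7]{Stacks}. Thus $\sigma$ extends to an affine \'etale neighborhood $V$ of $T$ in $\A^n_S$.

Lift a basis of the conormal bundle to functions $f_1,\dots,f_n$ in the ideal of $T$ in $V$. By Nakayama's lemma, they generate this ideal after we invert a function that equals $1$ on $T$.
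\end{proof}

\subsection{Noether normalization near a framed quasi-section}
The first lemma adapts the usual argument for contracting components of relative curves; compare \cite[\S 6.7]{BLR}.

\begin{lem}
\label{lem:contraction}
Let $C\to B$ be a finite type morphism of noetherian affine schemes. Let $f\in\O(C)$ be a non-zero-divisor whose zero scheme $D$ is finite over $B$. Then there are an affine open $C^\circ\subset C$ containing $D$ and a finite $B$-morphism $\psi:C^\circ\to\A^1_B$ whose zero set is $D$.
\end{lem}

\begin{proof}
Embed $C$ as an open subscheme of a projective $B$-scheme $\overline C$, and let $J$ be the ideal sheaf of the reduced complement. Being finite over $B$, the scheme $D$ is closed in $\overline C$. It is thus an effective Cartier divisor on $\overline C$, near which $J$ is the unit ideal. For $m\geq 1$ we have exact sequences
\[
0\longrightarrow J((m-1)D)\longrightarrow J(mD)\longrightarrow \O_D\cdot f^{-m}\longrightarrow 0 .
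\]
Since $D$ is affine, the maps $\HH^1(\overline C,J((m-1)D))\to \HH^1(\overline C,J(mD))$ are surjective. These are finitely generated modules over a noetherian ring, so the maps are bijective for large $m$. For such an $m$, the generator $f^{-m}$ lifts to a global section $\phi$ of $J(mD)$.

The sections $1$ and $\phi$ of $\O(mD)$ have no common zero, so they define a proper morphism $\overline C\to{\mathbb P}^1_B$. Let $C^\circ$ be the open set on which $\phi$ generates $\O(mD)$. Then $\psi=1/\phi:C^\circ\to\A^1_B$ is proper, and its zero set is $D$. As $\phi$ vanishes on $\overline C\setminus C$, the set $C^\circ$ is the principal open subset of $C$ defined by $f^m\phi$. Hence $\psi$ is also affine, and therefore finite.
\end{proof}

\begin{prop}
\label{prop:noether}
Let $V$ be an affine scheme \'etale over $\A^n_S$, with $n\geq 1$. Suppose the zero scheme $T$ of $f_1,\dots,f_n\in\O(V)$ is finite and surjective over $S$. Then some affine open $V'\subset V$ admits a finite surjective $S$-morphism $h:V'\to\A^n_S$.
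\end{prop}

\begin{proof}
The data and the hypotheses descend to a finitely generated subring of $A$, and the conclusion is stable under base change. So we may assume $A$ is noetherian. Put $B=\A^{n-1}_S$, with coordinates $u_1,\dots,u_{n-1}$, and let $C\subset V\times_S B$ be defined by
\[
f_i=u_if_n\qquad(1\le i\le n-1).
\]
The zero scheme of $f_n$ on $C$ is $D=T\times_SB$, which is finite over $B$. The projection to $V$ identifies $C\setminus D$ with the open set where $f_n\neq0$.

The $n$ functions $f_1-u_1f_n,\dots,f_{n-1}-u_{n-1}f_n,f_n$ define $D$ in the smooth $S$-scheme $V\times_SB$, and $D$ has codimension $n$ in each fiber over $S$. At each point of $D$ they therefore form a regular sequence, both on the fiber and on the total space \cite[11.3.8]{EGAIV}. It follows that $f_n$ is a non-zero-divisor on $C$ and on each fiber $C_s$, $s\in S$.

Take $C^\circ$ and $\psi$ as in Lemma~\ref{lem:contraction}, and set $V'=C^\circ\setminus D$. This is an affine open subscheme of $V$, and $\psi$ makes it finite over ${\mathbb G}_{\mathrm{m},B}$. Composing with $t\mapsto t+t^{-1}$ gives a finite morphism
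\[
h=(u_1,\dots,u_{n-1},\psi+\psi^{-1}):V'\longrightarrow\A^n_S .
\]
For $s\in S$, the divisor $D_s$ is non-empty and nowhere dense in $C^\circ_s$. So $V'_s$ is non-empty, hence of dimension $n$, and the finite morphism $h_s$ is surjective.
\end{proof}

\section{Constructing finite \'etale quasi-sections}
\label{sec:etale}
We now have a scheme with an \'etale map $g$ and a finite map $h$ to affine space. Over a field of characteristic $p$, adding large $p$-th powers to $g$ makes it finite without changing its differential. This idea appears in \cite{Kedlaya} and \cite{Achinger}, where it is traced to Katz, and \cite{Achinger} also gives a version for affinoids \'etale over a polydisc. Here we isolate a property of $A$ that lets a similar argument run relative to $S$. The main result is Theorem~\ref{thm:quasisection}.

\subsection{Perturbing a finite morphism}

\subsubsection*{Rings with property (Z)}
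\begin{defn}
A ring $A$ has \emph{property (Z)} if, for every finite subset $\Sigma\subset A$, there are an integer $N\geq 1$ and a subring $A_0\subset A$ such that $N\in\Jac(A_0)$ and $N\Sigma\subset A_0$.
\end{defn}

\begin{lem}
\label{lem:examplesZ}
Each ring listed in Theorem~\ref{thm:main1} has property (Z).
\end{lem}

\begin{proof}
In case (2), take $A_0=A$ and $N=p$. In case (3), take for $A_0$ the image of $R$ and for $N$ a large power of $p$. In case (4), let $A_0$ be a ring of definition. It is open, so $p^k\Sigma\subset A_0$ for large $k$. It is bounded and complete, so for $a\in A_0$ the geometric series inverts $1-pa$ in $A_0$.

Finally, suppose $A$ is semi-local, with residue fields $\kappa_1,\dots,\kappa_m$. Let $O_j\subset\kappa_j$ be a localization, at a maximal ideal, of the subring generated by the image of $\Sigma$. That subring is finitely generated over $\Z$, so the residue field of $O_j$ is finite, say of characteristic $p_j$. Put $N=\prod p_j$, and let $A_0$ be the preimage in $A$ of $\prod O_j$. Then $\Sigma\subset A_0$. For $a\in A_0$, the element $1+Na$ maps to a unit of $\prod O_j$. It is therefore a unit of $A$, and its inverse lies in $A_0$. Thus $N\in\Jac(A_0)$.
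\end{proof}

\subsubsection*{The perturbation}
\begin{prop}
\label{prop:perturb}
Assume $A$ has property (Z). Let $V=\Spec B$ be an $S$-scheme with an \'etale $S$-morphism $g=(g_1,\dots,g_n)$ and a finite surjective $S$-morphism $h=(h_1,\dots,h_n)$ to $\A^n_S$. Then, for a suitable integer $q$, the closed subscheme
\[
T=\{h_1^q+g_1=\dots=h_n^q+g_n=0\}\subset V
\]
is a finite \'etale cover of $S$.
\end{prop}

\begin{proof}
The forms $dg_j$ are a basis of $\Omega_{B/A}$. Write $dh_i=\sum_jm_{ij}\,dg_j$. For each of the finitely many elements $b\in\{g_i,m_{ij}\}$, fix an equation of integral dependence
\[
b^r+a_1(h)b^{r-1}+\dots+a_r(h)=0,
\]
where the $a_k$ are polynomials over $A$ in $n$ variables. Let $c\ge1$ bound the degrees of all these polynomials, and let $\Sigma$ be the set of their coefficients. Choose $N$ and $A_0$ for $\Sigma$ by property (Z), and put
\[
q=2cN^5,\qquad F_i=h_i^q+g_i .
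\]
For a valuation on $B$, write $H=\max(1,|h_1|,\dots,|h_n|)$. If $\gamma\ge1$ and $|a|\le\gamma$ for all $a\in\Sigma$, then $|a_k(h)|\le\gamma H^c$, so the equations above give
\begin{equation}
\label{eq:bound}
|g_i|\le\gamma H^c\quad\text{and}\quad |m_{ij}|\le\gamma H^c .
\end{equation}

\noindent{\bf Step 1.} We show that $T\to S$ is finite and surjective. Consider a valuation on $B$ that is bounded by $1$ on the subalgebra $A[F_1,\dots,F_n]$. Taking $\gamma=1$ in \eqref{eq:bound}, we get $|h_i|^q=|F_i-g_i|\le H^c$. Thus $H^q\le H^c$, and $H=1$ because $q>c$. So each $h_i$ is integral over $A[F_1,\dots,F_n]$, and $F:V\to\A^n_S$ is finite. Every fiber of $V\to S$ is non-empty of dimension $n$, so $F$ is also surjective. The claim follows, as $T$ is the preimage of the zero section.\newline

\noindent{\bf Step 2.} Let $C_0$ be the integral closure in $\O(T)$ of the image of $A_0$. We claim that
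\[
N^4h_i^{q-1}m_{ij}\in C_0 .
\]
Consider a valuation on $\O(T)$ that is bounded by $1$ on the image of $A_0$. We must show that $|N^4h_i^{q-1}m_{ij}|\le1$, which is clear if $|N|=0$. Otherwise put $\gamma=|N|^{-1}\geq 1$. Since $N\Sigma\subset A_0$, the bounds \eqref{eq:bound} apply. On $T$ we have $h_i^q=-g_i$, so
\[
H^{2c}\le H^q\le\gamma H^c .
\]
Hence $H^c\le\gamma$. It follows that $H^q\le\gamma^2$ and $|m_{ij}|\le\gamma^2$, so $|h_i^{q-1}m_{ij}|\le\gamma^4$, as required.\newline

\noindent{\bf Step 3.} In the basis $dg_j$, the Jacobian matrix of $F$ is $(\delta_{ij}+qh_i^{q-1}m_{ij})$. Since $N^5$ divides $q$, Step 2 shows that its determinant restricts on $T$ to an element of $1+NC_0$. Maximal ideals of $C_0$ contract to maximal ideals of $A_0$, so $N\in\Jac(C_0)$. The determinant is therefore a unit on $T$, and $T\to S$ is \'etale.
\end{proof}

\subsection{The existence theorem}

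\begin{thm}
\label{thm:quasisection}
Assume $A$ has property (Z), and let $Y\to S$ be smooth and quasi-projective.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The morphism $Y\to S$ has a finite \'etale quasi-section if and only if it has a finite syntomic quasi-section.
\item If $Y\to S$ is projective and surjective, then it has a finite \'etale quasi-section.
\end{enumerate}
\end{thm}

\begin{proof}
\'Etale morphisms are syntomic, which gives one implication in Point (1). Conversely, suppose there is a finite syntomic quasi-section. Lemma~\ref{lem:neighborhood} and Proposition~\ref{prop:noether} yield an affine scheme $V'$ over $Y$ with an \'etale $S$-morphism and a finite surjective $S$-morphism to $\A^n_S$. Proposition~\ref{prop:perturb} provides a finite \'etale quasi-section of $V'$, and hence of $Y$.

For Point (2), decompose $Y$ according to its relative dimension. Each piece has open and closed image in $S$. So $S$ is a finite disjoint union of affine schemes, over each of which one piece of $Y$ is surjective. By \cite[Theorem 6.3(3)]{GLL}, a projective syntomic morphism to an affine scheme whose fibers all have the same dimension $d\geq 0$ has a finite syntomic quasi-section. Now apply Point (1).
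\end{proof}

\begin{cor}
\label{cor:splitting}
Assume $A$ has property (Z); for example, $A$ may be an affinoid algebra over a complete non-archimedean field of positive residue characteristic.
\begin{enumerate}[noitemsep,topsep=1pt]
\item Every vector bundle of constant rank on $S$ becomes a direct sum of line bundles on a finite \'etale cover.
\item Every reductive $S$-group scheme acquires a Borel subgroup and a maximal torus on a finite \'etale cover.
\item If $Y\to S$ is a smooth projective surjection of connected schemes, then $\pi_1(Y)\to\pi_1(S)$ splits over an open subgroup of $\pi_1(S)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Theorem~\ref{thm:quasisection} to the flag bundle, and recall that flags split on affine schemes. For (2), apply it to the scheme of Borel subgroups, which is smooth and projective; over an affine base, a Borel subgroup contains a maximal torus \cite[Exp.~XXII, 5.8.3 and 5.9.7]{SGA3}. For (3), take a connected finite \'etale quasi-section $T\to Y$. The composite $\pi_1(T)\to\pi_1(Y)\to\pi_1(S)$ is the inclusion of an open subgroup.
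\end{proof}

\begin{ex}
\label{ex:charzero}
Some hypothesis on $A$ is necessary. Let $R$ be the coordinate ring of the complex quadric $x_1y_1+x_2y_2=z(1+z)$. This variety has the homotopy type of the $4$-sphere, so it is simply connected, and $\Pic(R)=0$. It carries a vector bundle $P$ of rank $2$ that is not stably free \cite[Theorem 4.3.4]{ADF}. Thus ${\mathbb P}(P)$ has no finite \'etale quasi-section over $R$.

The same is true over $R(\!(t))$, which is an affinoid algebra over $\cplx(\!(t))$. By Abhyankar's lemma, purity of the branch locus, and the simple connectedness of $\Spec R[\![t]\!]$, any finite \'etale cover acquires a section over $R(\!(s))$, where $s^m=t$ for some $m$. We have $\Pic(R(\!(s)))=0$, since this group is a quotient of $\Pic(R[\![s]\!])=\Pic(R)$. Also, the transfer $\KK_0(R)\to\KK_0(R[\![s]\!])$ along $s=0$ vanishes, so the localization sequence shows that $\KK_0(R)\to\KK_0(R(\!(s)))$ is injective. Hence $P$ is not a sum of line bundles over $R(\!(s))$.
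\end{ex}

\section{The \texorpdfstring{$K(\pi,1)$}{K(pi,1)} property}
\label{sec:kpi1}
We now apply Theorem~\ref{thm:quasisection} to cohomology. A class is first killed by a finite syntomic cover. It then vanishes on an \'etale neighborhood of that cover in affine space, and this neighborhood has a finite \'etale quasi-section.

\subsection{Killing cohomology by finite syntomic covers}
A ring is \emph{absolutely integrally closed} if every monic polynomial over it is a product of monic linear factors. We do not require it to be a domain. The following lemma is known; it goes back to Gabber, and the idea of the proof is that of \cite[\'Etale Cohomology, ``Absolutely integrally closed vanishing'']{Stacks}. We include an argument for completeness.

\begin{lem}
\label{lem:aic}
If $R$ is absolutely integrally closed and $M$ is a finite abelian group, then $\HH^i(\Spec R,M)=0$ for $i>0$.
\end{lem}

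\begin{proof}
We may assume $M=\Z/\ell$ with $\ell$ prime, and we argue by induction on $i$, for all $R$ at once. Localizations of $R$ are absolutely integrally closed. In particular, the local rings of $R$ are strictly henselian, so a class $\alpha$ of degree $i>0$ vanishes Zariski locally. It therefore suffices to show that the set of $f\in R$ with $\alpha|_{D(f)}=0$ is closed under addition, since it is then the unit ideal.

Given $f$ and $g$ in this set, replace $R$ by $R_{f+g}$, so that $D(f)$ and $D(g)$ cover $\Spec R$. By the Mayer--Vietoris sequence, $\alpha$ comes from $\HH^{i-1}(D(fg),M)$. For $i\ge2$ this group vanishes by induction. For $i=1$, it suffices to write each idempotent $e\in R_{fg}$, viewed as a function $D(fg)\to\{0,1\}\subset\Z/\ell$, as a difference of locally constant functions defined on $D(f)$ and on $D(g)$.\newline

\noindent{\bf Step 1.} Choose $k\geq 1$ such that $(fg)^{k-1}e$ lifts to $R$. Choose $\phi\in R$ with $\phi\equiv0 \bmod f^k$ and $\phi\equiv1\bmod g^k$, and a root $\zeta\in R$ of the $\ell$-th cyclotomic polynomial. We construct a unit $u$ with $u\equiv1\bmod f^k$ and $u\equiv\zeta\bmod g^k$.

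Put $a=1+(\zeta-1)\phi$ and $b=(fg)^k$. Then $a^{2\ell}\equiv1\bmod b$, and so $(a,b)^{2\ell-1}=R$. Hence there are $r_j\in R$ with
\[
a^{2\ell}+\sum_{j=0}^{2\ell-1}r_j(-a)^jb^{2\ell-j}=1 .
\]
Let $y\in R$ satisfy $y^{2\ell}+\sum_jr_jy^j=0$, and put $u=a+by$. Multiplying the equation for $y$ by $b^{2\ell}$ and reducing modulo $u$ gives $1=0$. So $u$ is a unit, and it satisfies the required congruences.\newline

\noindent{\bf Step 2.} For $j\in\Z/\ell$ put $c_j=1+\zeta+\dots+\zeta^{j-1}$, with $c_0=0$. The pairwise differences of the $c_j$ are cyclotomic units, and $\zeta c_j+1=c_{j+1}$. The elements $z_j=uc_j+\phi$ also have unit differences, and
\[
z_j\equiv c_j\bmod f^k,\qquad z_{j-1}\equiv c_{j}\bmod g^k .
\]
By the choice of $k$, there are $w_j\in R_g$ and $w'_j\in R_f$ with $w_j\equiv c_j\bmod f$ and $w_j'\equiv c_j\bmod g$, whose images in $R_{fg}$ are
\[
w_j=c_j+e(z_j-c_j),\qquad w_j'=c_j+e(z_{j-1}-c_j).
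\]
The pairwise differences of the $w_j$ vanish nowhere, so they are units, and likewise for the $w_j'$. On $D(fg)$ we have $w_j=w'_{j+e}$. Thus $\prod_j(X-w_j)$ and $\prod_j(X-w_j')$ glue to a monic polynomial over $R$, which has a root $t\in R$. There are unique locally constant functions $m:D(g)\to\Z/\ell$ and $m':D(f)\to\Z/\ell$ with $t=w_m$ and $t=w'_{m'}$. On $D(fg)$ they satisfy $m'-m=e$.
\end{proof}

\begin{cor}
\label{cor:syntomickill}
Let $\F$ be a local system on an affine scheme $S$. For $i>0$, each class in $\HH^i(S,\F)$ vanishes on a finite syntomic cover of $S$.
\end{cor}

\begin{proof}
After passing to a finite \'etale cover and decomposing it into finitely many open and closed pieces, we may assume $\F$ is constant. Freely adjoin to $A$ a root of every non-constant monic polynomial, and repeat this countably many times. The resulting ring is absolutely integrally closed. It is a filtered colimit of $A$-algebras obtained by finitely many extensions of the form $R\to R[X]/(P)$ with $P$ monic and non-constant, and these are finite syntomic covers. Now apply Lemma~\ref{lem:aic}.
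\end{proof}

\subsection{Killing cohomology by finite \'etale covers}
Gabber's theorem \cite[Theorem 1]{Gabber} states that if $(R,I)$ is a henselian pair and $\F$ is a torsion abelian sheaf on $\Spec R$, then $\HH^*(\Spec R,\F)\to\HH^*(\Spec R/I,\F)$ is an isomorphism.

\begin{thm}
\label{thm:kpi1}
Assume $A$ has property (Z), and let $\F$ be a local system on $S=\Spec A$. For $i>0$, each class $\alpha\in\HH^i(S,\F)$ vanishes on a finite \'etale cover of $S$. If $S$ is connected, then it is a $K(\pi,1)$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:syntomickill}, the class $\alpha$ vanishes on a finite syntomic cover $T$. Embed $T$ in $\A^n_S$. By Gabber's theorem, $\alpha$ vanishes on the henselization of $\A^n_S$ along $T$, and hence on some affine \'etale neighborhood $Y$ of $T$ in $\A^n_S$. Now $Y$ is smooth and affine over $S$, and $T\to Y$ is a finite syntomic quasi-section. Theorem~\ref{thm:quasisection} gives a finite \'etale cover $S'\to S$ that factors through $Y$. Then $\alpha$ vanishes on $S'$.

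Suppose $S$ is connected, and let $\widetilde S$ be its universal pro-finite-\'etale cover. For a finite \'etale morphism $\rho:S_1\to S$, the sheaf $\rho_*\rho^*\F$ is a local system with cohomology $\HH^*(S_1,\F)$. Applying the first assertion to it, we see that classes of positive degree on $S_1$ also vanish on finite \'etale covers. Hence $\HH^i(\widetilde S,\F)=0$ for $i>0$, and the Hochschild--Serre spectral sequence shows that $S$ is a $K(\pi,1)$.
\end{proof}

\begin{rem}
If $S$ is in addition noetherian and geometrically unibranch, the theorem says that its higher \'etale homotopy groups vanish; see \cite[\S 4]{Achinger}. For a local ring $\O_{X,x}$, the theorem concerns the limit of the open neighborhoods of $x$. We do not claim that any single neighborhood is a $K(\pi,1)$.
\end{rem}

In mixed characteristic, one obtains covers that are unramified along the whole special fiber at once.

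\begin{cor}
Let $R$ be any ring, let $p$ be a prime, and let $R'$ be either $R$ or $R[1/p]$. Let $\alpha$ be a cohomology class of positive degree with coefficients in a local system on $\Spec R'$, and let $Y\to\Spec R'$ be a smooth projective surjection. Then, for some $u\in1+pR$, there is a finite \'etale cover of $\Spec R'[1/u]$ over which $\alpha$ vanishes and $Y$ has a section.
\end{cor}

\begin{proof}
The prime $p$ lies in the Jacobson radical of $(1+pR)^{-1}R$, so $(1+pR)^{-1}R'$ has property (Z). Apply Theorems~\ref{thm:quasisection} and \ref{thm:kpi1} over this ring, and spread out.
\end{proof}

\subsection{The isotrivial topology}

\begin{thm}
\label{thm:isotrivial}
If $X$ is a scheme and $\F$ is a local system on $X$, then $\mathrm{R}^i\varepsilon_*\F=0$ for $i>0$. Consequently, $\HH^*(X_{\iso},\varepsilon_*\F)\to\HH^*(X_{\et},\F)$ is an isomorphism.
\end{thm}

\begin{proof}
The sheaf $\mathrm{R}^i\varepsilon_*\F$ is associated with the presheaf $U\mapsto\HH^i(U,\F)$. Take $\alpha\in\HH^i(U,\F)$ with $i>0$, and a point $x\in U$. By Lemma~\ref{lem:examplesZ} and Theorem~\ref{thm:kpi1}, the class $\alpha$ vanishes on a finite \'etale cover of $\Spec\O_{U,x}$. This cover extends to a finite \'etale cover of an open neighborhood of $x$, and $\alpha$ vanishes on the extension once the neighborhood is small enough. As $x$ varies, we obtain a covering of $U$ in $X_{\iso}$ that kills $\alpha$. The last assertion follows from the Leray spectral sequence.
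\end{proof}

\begin{ex}
\label{ex:constructible}
Theorem~\ref{thm:isotrivial} fails for constructible sheaves. Let $k$ be an algebraically closed field of characteristic not $2$, and define $\rho:C=\Spec k[s]\to X=\Spec k[t]$ by $t=s^2(s-1)$. Let $j$ be the inclusion of $C\setminus\{0,1\}$ in $C$, and put ${\mathscr G}=\rho_*j_!\Z/2$. Let
\[
\alpha\in\HH^1(X,{\mathscr G})=\HH^1(C,j_!\Z/2)
\]
be the boundary of a non-constant function $\{0,1\}\to\Z/2$. If $\alpha$ came from $\HH^1(X_{\iso},\varepsilon_*{\mathscr G})$, it would vanish locally in $X_{\iso}$. There would then be a chain of pointed connected curves
\[
(U_m,u_m)\longrightarrow\cdots\longrightarrow(U_0,u_0)=(X,0),
\]
each map being an open immersion or finite \'etale, such that $\alpha$ vanishes on $U_m$.

We claim that $s^3-s^2-t$ has Galois group ${\mathfrak S}_3$ over the function field of each $U_i$. The inertia group at $u_i$ is generated by a transposition. Since the cubic is irreducible over $k(t)$, this proves the claim for $i=0$. Suppose it holds for $U_i$. The transpositions generate ${\mathfrak S}_3$, so the splitting field has no non-trivial Galois subextension that is unramified at $u_i$. It is therefore linearly disjoint from the Galois closure of any connected finite \'etale cover of $U_i$, and the claim follows for $U_{i+1}$.

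Thus $C\times_XU_m$ is connected. It has points over both $s=0$ and $s=1$, so the function defining $\alpha$ does not extend to a locally constant function on it. Hence $\alpha$ does not vanish on $U_m$, a contradiction.
\end{ex}

\begin{footnotesize}
\begin{thebibliography}{EHK$^+$21}

\bibitem[Ach15]{AchingerLog}
P.~Achinger.
\newblock $K(\pi,1)$-neighborhoods and comparison theorems.
\newblock {\em Compos. Math.}, 151:1945--1964, 2015.

\bibitem[Ach17]{Achinger}
P.~Achinger.
\newblock Wild ramification and $K(\pi,1)$ spaces.
\newblock {\em Invent. Math.}, 210:453--499, 2017.

\bibitem[ADF17]{ADF}
A.~Asok, B.~Doran, and J.~Fasel.
\newblock Smooth models of motivic spheres and the clutching construction.
\newblock {\em Int. Math. Res. Not.}, 2017(6):1890--1925, 2017.

\bibitem[Bas68]{Bass}
H.~Bass.
\newblock {\em Algebraic $K$-theory}.
\newblock Benjamin, New York, 1968.

\bibitem[BLR90]{BLR}
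S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud.
\newblock {\em N\'eron models}.
\newblock Springer, Berlin, 1990.

\bibitem[EGA IV]{EGAIV}
A.~Grothendieck.
\newblock \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie.
\newblock {\em Publ. Math. IH\'ES}, 28, 1966.

\bibitem[EHK$^+$21]{EHKSY}
E.~Elmanto, M.~Hoyois, A.~A. Khan, V.~Sosnilo, and M.~Yakerson.
\newblock Motivic infinite loop spaces.
\newblock {\em Camb. J. Math.}, 9:431--549, 2021.

\bibitem[Fal88]{Faltings}
G.~Faltings.
\newblock $p$-adic Hodge theory.
\newblock {\em J. Amer. Math. Soc.}, 1:255--299, 1988.

\bibitem[Fer75]{Ferrand}
D.~Ferrand.
\newblock Courbes gauches et fibr\'es de rang $2$.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 281:345--347, 1975.

\bibitem[Gab94]{Gabber}
O.~Gabber.
\newblock Affine analog of the proper base change theorem.
\newblock {\em Israel J. Math.}, 87:325--335, 1994.

\bibitem[GLL15]{GLL}
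O.~Gabber, Q.~Liu, and D.~Lorenzini.
\newblock Hypersurfaces in projective schemes and a moving lemma.
\newblock {\em Duke Math. J.}, 164:1187--1270, 2015.

\bibitem[Hub93]{Huber}
R.~Huber.
\newblock Continuous valuations.
\newblock {\em Math. Z.}, 212:455--477, 1993.

\bibitem[Ked05]{Kedlaya}
K.~S. Kedlaya.
\newblock More \'etale covers of affine spaces in positive characteristic.
\newblock {\em J. Algebraic Geom.}, 14:187--192, 2005.

\bibitem[Lyu92]{Lyubeznik}
G.~Lyubeznik.
\newblock The number of defining equations of affine algebraic sets.
\newblock {\em Amer. J. Math.}, 114:413--463, 1992.

\bibitem[Sch13]{Scholze}
P.~Scholze.
\newblock $p$-adic Hodge theory for rigid-analytic varieties.
\newblock {\em Forum Math. Pi}, 1:e1, 2013.

\bibitem[Ser58]{Serre}
J.-P. Serre.
\newblock Espaces fibr\'es alg\'ebriques.
\newblock In {\em S\'eminaire C.~Chevalley, Anneaux de Chow et applications}, Exp.~1. Paris, 1958.

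\bibitem[SGA 3]{SGA3}
M.~Demazure and A.~Grothendieck.
\newblock {\em Sch\'emas en groupes III}, volume 153 of {\em Lecture Notes in Mathematics}.
\newblock Springer, Berlin, 1970.

\bibitem[SGA 4]{SGA4}
M.~Artin, A.~Grothendieck, and J.-L. Verdier.
\newblock {\em Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, volume 305 of {\em Lecture Notes in Mathematics}.
\newblock Springer, Berlin, 1973.

\bibitem[Sta]{Stacks}
The Stacks Project Authors.
\newblock {\em Stacks Project}.
\newblock \url{https://stacks.math.columbia.edu}.

\bibitem[Tam03]{Tamagawa}
A.~Tamagawa.
\newblock Unramified Skolem problems and unramified arithmetic Bertini theorems in positive characteristic.
\newblock {\em Doc. Math.}, Extra Volume Kato:789--831, 2003.

\bibitem[Wei89]{Weibel}
C.~A. Weibel.
\newblock Homotopy algebraic $K$-theory.
\newblock In {\em Algebraic $K$-theory and algebraic number theory}, volume~83 of {\em Contemp. Math.}, pages 461--488. Amer. Math. Soc., 1989.

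\end{thebibliography}
\end{footnotesize}
\end{document}
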